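\documentclass[a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\allowdisplaybreaks
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\N}{\mathrm{N}}
\newcommand{\bigO}{\mathcal{O}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\FF}{\mathfrak{F}}
\newcommand{\s}{\mathfrak{s}}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\zz}{\boldsymbol{\zeta}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\im}{\mathrm{Im}\,}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\begin{document}
\title{Exponential moments for counting statistics\\ of the Laughlin plasma}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

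\begin{abstract}
We prove a complete large $n$ expansion for the joint moment generating function of counting statistics of the two-dimensional Coulomb gas at $\beta=6$, the non-determinantal gas associated with Laughlin's state at filling $1/3$. The expansion holds for real exponents in a fixed neighborhood of $0$ and for merging boundaries. It covers all smooth potentials and domains on the sphere, and concentric disks in the bulk of a rotation-invariant droplet. Its perimeter and curvature coefficients are universal. We deduce expansions of all joint cumulants, a central limit theorem, and a large deviation rate for charge fluctuations comparable to the perimeter. The proof builds on the recently established Laughlin spectral gap.
\end{abstract}

\section{Introduction and statement of results}

The number of particles of a two-dimensional Coulomb gas in a given region is well understood at inverse temperature $\beta=2$, where the gas is determinantal \cite{Lacroix,CE,FL,Ch,CL,MMO}. Its cumulant generating function consists of an area term, a perimeter term and a series of corrections. A similar structure is predicted at other temperatures \cite{MY,JLM,BESW1,BESW2}, but we know of no proof of such an expansion for any $\beta\neq2$. This paper gives one for $\beta=6$.

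\medskip Let $\Delta=\partial\bar\partial$, $dA=d^2z/\pi$ and $k:=3n-1$. The Laughlin plasma with potential $Q$ is the probability measure
\begin{align}\label{gas}
\frac{1}{Z_n}\prod_{1\le i<j\le n}|z_i-z_j|^{6}\prod_{j=1}^n e^{-kQ(z_j)}dA(z_j),\qquad z_1,\dots,z_n\in\C .
\end{align}
We assume that $Q$ is smooth and $\Delta Q>0$. We call $Q$ \emph{spherical} if $Q-\varphi_0$, where $\varphi_0:=\ln(1+|z|^2)$, extends smoothly to the Riemann sphere $\hat\C$, and $\Delta Q\,|dz|^2$ extends to a Riemannian metric on $\hat\C$. The particles then fill the sphere. We call $Q$ \emph{planar} if it is rotation-invariant and $\int_\C\Delta Q\,dA>1$. The particles then fill the disk $|z|\le r_*$ of $\Delta Q\,dA$-mass one. For $Q=|z|^2$ and $Q=\varphi_0$, \eqref{gas} is the squared modulus of the wave functions of Laughlin \cite{Laughlin} and Haldane \cite{Haldane}, respectively.

\medskip Let $\Omega$ be an open set with smooth nonempty boundary and Euler characteristic $\chi(\Omega)$. Its area $|\Omega|$, its perimeter $|\partial\Omega|$, the arclength $d\ell$ and the geodesic curvature $\varkappa$ of $\partial\Omega$ all refer to the metric $\Delta Q\,|dz|^2$. Let $\delta$ be the signed distance to $\partial\Omega$ in this metric, negative in $\Omega$. Given $\s_1<\dots<\s_m$, we consider the merging domains and their counting statistics
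\begin{align*}
\Omega_j:=\{z:\delta(z)<\s_j/\sqrt k\},\qquad \N(\Omega_j):=\#\{i:z_i\in\Omega_j\},\qquad j=1,\dots,m.
\end{align*}
For centered disks this is the critical regime of Charlier and Lenells \cite{CL}. We prove the following.
\begin{itemize}
\item Theorems \ref{thm:sphere} and \ref{thm:plane} expand $\E\big[\prod_je^{u_j\N(\Omega_j)}\big]$ to all orders, for spherical and for planar potentials.
\item Corollary \ref{coro} gives all joint cumulants, the joint fluctuations, and the probabilities of moderate and large deviations.
\end{itemize}

At $\beta=2$, Charles and Estienne \cite{CE} expanded the cumulants for smooth bulk domains to all orders. For disks, two and then three terms of the generating function were found in \cite{Lacroix,FL}, and four terms in \cite{Ch,CL}. The number variance for general potentials is treated in \cite{MMO}. All these proofs start from a determinant. For general $\beta$, there are central limit theorems for smooth statistics \cite{LS,BBNY}, and Lebl\'e \cite{Leble} showed that the number variance in a disk of microscopic radius $R$ is $o(R^2)$. The expected order is $R$. Boursier and Lebl\'e \cite{BL} have recently established a fluid phase for small $\beta$. For the Laughlin state, the perimeter law and the behavior of higher cumulants have been studied by heuristic expansions and Monte Carlo simulations \cite{BESW1,BESW2}.

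\medskip The error functions of \cite{CL} will be replaced by correlation functions of an infinite plasma. Put $L:=(\ln k)^2$ and $D_L:=\{|\zeta|<L\}$. For a bounded Borel function $F:\C\to\R$, let $\rho_{n,F}(\zeta_1,\dots,\zeta_r)$ be the correlation functions, with respect to $dA$, of the gas \eqref{gas} with $e^{-kQ}$ replaced by
\begin{align}\label{wnF}
w_{n,F}(\zeta):=\begin{cases}e^{-|\zeta|^2+F(\zeta)},&\zeta\in D_L,\\ (1+|\zeta|^2/k)^{-k},&\zeta\notin D_L.\end{cases}
\end{align}
A superscript $T$ denotes truncated (connected) correlation functions.

\begin{lemma}\label{lem:limit}
There is $\varepsilon_1>0$ such that $\rho_F:=\lim_{n\to\infty}\rho_{n,F}$ exists whenever $\sup|F|\le\varepsilon_1$. Moreover, $|\rho_F^T(\zeta_1,\dots,\zeta_r)|\le C_re^{-c_r\max|\zeta_i-\zeta_j|}$, uniformly in $F$.
\end{lemma}

This is proved in Section \ref{sec:sphere}. Set $u_0:=\varepsilon_1/2$ and $U:=\{\vec u\in\R^m:\sum_j|u_j|\le u_0\}$. For $\vec u\in U$, define $\mathsf f(s):=\sum_ju_j\mathbf 1_{s<\s_j}$ and
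\begin{align}\label{Lambda}
\Lambda(\vec u,\vec\s):=-\frac1{2\pi}\int_0^1(1-t)\int_\R\int_\C\big(\mathsf f(s)-\mathsf f(\re\zeta)\big)^2\rho^T_{t\mathsf f\circ\mathrm{Re}}(s,\zeta)\,dA(\zeta)\,ds\,dt .
\end{align}

\begin{theorem}\label{thm:sphere}(Spherical potentials)

\noindent Let $Q$ be spherical, and fix $\Omega\subset\hat\C$ and $\s_1<\dots<\s_m$. There are functions $C_1,C_2,\ldots\in C^\infty(U)$ such that, for every $p$, as $n\to+\infty$,
\begin{align}\label{main}
\E\bigg[\prod_{j=1}^me^{u_j\N(\Omega_j)}\bigg]=\exp\bigg(C_1k+C_2\sqrt k+C_3+\sum_{i=4}^{p}C_ik^{\frac{3-i}2}+\bigO\big(k^{\frac{2-p}2}\big)\bigg).
\end{align}
The error bound is uniform on $U$ and also holds for every $\vec u$-derivative of the error term. We have
\begin{align*}
&C_1=\frac{|\Omega|}{3\pi}\sum_ju_j,\qquad C_2=|\partial\Omega|\bigg(\frac1{3\pi}\sum_ju_j\s_j+\Lambda(\vec u,\vec\s)\bigg),\\
&C_3=\frac{\chi(\Omega)}6\sum_ju_j+\bigg(\frac1{12\pi}\sum_ju_j(2\s_j^2-1)+\Theta(\vec u,\vec\s)\bigg)\int_{\partial\Omega}\varkappa\,d\ell ,
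\end{align*}
where $\Theta$, like $\Lambda$, is independent of $Q$ and $\Omega$ and is $\bigO(|\vec u|^2)$. The Hessian $\Sigma$ of $\Lambda$ at $\vec u=\vec0$ is positive definite, with
\begin{align}\label{positive}
\vec u\cdot\Sigma\vec u\ge\frac1{6\pi^{3/2}}\iint_{\R^2}\big(\mathsf f(s)-\mathsf f(s')\big)^2e^{-(s-s')^2}ds\,ds'.
\end{align}
If $m=1$ and $\s_1=0$, then $C_i(u)-uC_i'(0)$ is even for even $i$ and odd for odd $i$.
\end{theorem}

\begin{theorem}\label{thm:plane}(Planar potentials)

\noindent Let $Q$ be planar and $\overline\Omega\subset\{|z|<r_*\}$. If $\Omega$ is rotation-invariant, then all conclusions of Theorem \ref{thm:sphere} hold, with the same $\Lambda$ and $\Theta$. For arbitrary $\Omega$, they hold for all derivatives at $\vec u=\vec0$ of the logarithm of \eqref{main}.
\end{theorem}

\begin{remark}
The constant $u_0$ is absolute, but we have not estimated it. Unlike the results of \cite{CL} for $\beta=2$, ours do not cover large or complex $u_j$, the edge of the droplet, or singular potentials. We have no closed formulas for $\Lambda$ and $\Theta$. The proofs rely on the spectral gap theorem of the preprint \cite{OAI}, which is stated in Appendix \ref{app}.
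\end{remark}

\begin{corollary}\label{coro}
Let $Q$ and $\Omega$ be as in either theorem.

\smallskip\noindent(a) (cumulants) Each joint cumulant of $\N(\Omega_1),\dots,\N(\Omega_m)$ has a complete expansion in powers of $k^{-1/2}$, obtained by differentiating the exponent in \eqref{main} at $\vec u=\vec0$. In particular, with $\Lambda(u):=\Lambda(u,0)$ and $\Theta(u):=\Theta(u,0)$, the cumulants of $\N(\Omega)$ satisfy
\begin{align*}
\kappa_j=\begin{cases}\Lambda^{(j)}(0)\,|\partial\Omega|\sqrt k+\bigO(k^{-1/2}),&j\text{ even},\\[2pt]
\Theta^{(j)}(0)\int_{\partial\Omega}\varkappa\,d\ell+\bigO(k^{-1}),&j\ge3\text{ odd},\end{cases}\qquad \Lambda''(0)\ge\frac1{6\pi^{3/2}} .
\end{align*}
For $Q=|z|^2$, the odd cumulants of order $j\ge3$ thus converge to the topological quantities $2\pi\chi(\Omega)\Theta^{(j)}(0)$.

\smallskip\noindent(b) (joint fluctuations) The vector $(|\partial\Omega|\sqrt k)^{-1/2}\big(\N(\Omega_j)-\E\N(\Omega_j)\big)_{j=1}^m$ converges in law to a centered Gaussian vector with covariance matrix $\Sigma$.

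\smallskip\noindent(c) (deviations) If $Q$ is planar, assume that $\Omega$ is rotation-invariant. Let $\Lambda^*(a):=\sup_{|u|\le u_0}(ua-\Lambda(u))$. There is an absolute $a_0>0$ such that, if $0<a_k\le a_0$ and $a_kk^{1/4}\to+\infty$, then
\begin{align*}
\ln\mathbb P\Big(\pm\big(\N(\Omega)-\E\N(\Omega)\big)\ge a_k|\partial\Omega|\sqrt k\Big)=-(1+o(1))\,\Lambda^*(a_k)\,|\partial\Omega|\sqrt k .
\end{align*}
\end{corollary}

\begin{remark}
These results confirm several predictions.
\begin{itemize}
\item Part (a) gives the perimeter law for even cumulants and the finite limit of odd cumulants discussed in \cite{BESW1,BESW2}. It has the structure proved in \cite{CE} for $\beta=2$.
\item With $R=\sqrt k$ and $a_k|\partial\Omega|=R^{\alpha-1}$, part (c) is the Jancovici--Lebowitz--Manificat law \cite{JLM} for $\frac12<\alpha<1$, with its exact constant. Constant $a_k$ corresponds to the critical exponent $\alpha=1$.
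\item The term of $C_3$ that is linear in $\vec u$ comes from the curvature correction to the density predicted in \cite{ZW,CLW}; see \eqref{density}.
\end{itemize}
\end{remark}

\begin{proof}[Proof of Corollary \ref{coro}]
Part (a) restates the theorems. By (a), all joint cumulants of order at least $2$ are $\bigO(\sqrt k)$, and (b) follows by the method of cumulants. For (c), write $\lambda=|\partial\Omega|\sqrt k$ and $Y=\N(\Omega)-\E\N(\Omega)$. Then $\ln\E e^{uY}=\lambda\Lambda(u)+\bigO(1)$, and this may be differentiated. Near $0$ we have $\Lambda''>0$ and $\Lambda^*(a)\asymp a^2$. Chebyshev's inequality gives the upper bound. For the lower bound, fix a small $\eta>0$ and choose $u$ with $\Lambda'(u)=(1+\eta)a_k$. Under the measure tilted by $e^{uY}$, $Y$ has mean $(1+\eta)a_k\lambda+\bigO(1)$ and variance $\bigO(\lambda)$. It therefore lies in $[a_k\lambda,(1+2\eta)a_k\lambda]$ with probability tending to $1$. Hence $\ln\mathbb P(Y\ge a_k\lambda)\ge-\lambda(\Lambda^*(a_k)+\bigO(\eta a_k^2))-\bigO(1)$. Let $\eta\to0$. The other sign is the same, since $\Lambda$ is even.
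\end{proof}

\textbf{Fermions.} Our substitute for a determinant is Haldane's Hamiltonian \cite{Haldane}, which annihilates $\prod_{i<j}(z_i-z_j)^3$. The factor $\prod_je^{u_j\N(\Omega_j)}$ changes the one-particle scalar product, and with it the Hamiltonian. We first show that the gap of \cite{OAI} survives this change and an arbitrary smooth change of the metric. We then show that local statistics depend only on the local weight. They depend neither on $n$ nor on a harmonic term in the potential. After that, \eqref{main} is a Taylor expansion around a straight interface in a flat plasma.

\medskip\textbf{Related works.} The gap constant of \cite{OAI} has been improved in \cite{SK,Gao}, and stability under weak additive potentials is proved in \cite{OAI2}. Liu and Zhu \cite{LZ} pull the gap inequality back through a one-particle contraction, in order to treat planar weights whose Toeplitz operator is close to a constant. Lemma \ref{lem:gap} uses the same device. Our weights are not globally close to a homogeneous one, so we combine it with a localization and an averaging in the spirit of Knabe \cite{Knabe}. That a gap implies clustering and local response is a known principle \cite{HK,NS,BMNS}; our version is modeled on the Helffer--Sj\"ostrand representation \cite{HS}. Clustering of Laughlin states on thin cylinders is proved in \cite{SW}. Lemma \ref{lem:local} is a variant of the weighted $\bar\partial$-estimates in \cite{Delin}.

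\section{Proof of Theorem \ref{thm:sphere}}\label{sec:sphere}

Fix a convex set $\mathcal K\ni\varphi_0$ of spherical potentials $\varphi$ such that the functions $\varphi-\varphi_0$ are bounded in $C^\infty(\hat\C)$ and $\Delta\varphi/\Delta\varphi_0$ is bounded below by a positive constant. All statements are for integers $k\ge k_0(\mathcal K)$. Up to and including Lemma \ref{lem:gap}, the constants $C,c>0$ are absolute. We write $\bigO(k^{-\infty})$ for a quantity that is $\bigO(k^{-p})$ for all $p$.

For $\varphi\in\mathcal K$, let $d$ be the distance of the metric $k\Delta\varphi|dz|^2$, and let $d\sigma:=k\Delta\varphi\,dA$. Balls refer to $d$. The curvature is $\bigO(1/k)$, so $\int e^{-cd(x,y)}d\sigma(y)$ is bounded for each $c>0$. A weight
\[
w=e^{-k\varphi+f},\qquad\varphi\in\mathcal K,
\]
is called \emph{$\varepsilon$-admissible} if $f$ is a bounded real Borel function with oscillation at most $\varepsilon$ on every ball of radius $2L$. The entire functions in $L^2(w\,dA)$ form the space $\hh$ of polynomials of degree at most $k-2$. Let $\Pi$ be the orthogonal projection onto $\hh$, and let $T_g:=\Pi g\Pi$. Scalar products are antilinear in the first slot.

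A M\"obius map $\mathcal M(z)=(\alpha z+\beta)/(\gamma z+\gamma')$ of determinant $1$ acts by $\varphi\mapsto\varphi\circ\mathcal M+\ln|\gamma z+\gamma'|^2$ and $v\mapsto(\gamma z+\gamma')^{k-2}v\circ\mathcal M$. This preserves norms and, for $k=3n-1$, the form of \eqref{gas}. Every $x\in\hat\C$ is the origin of a M\"obius coordinate, unique up to rotation, in which $\Delta\varphi=1+\bigO(|z|^2)$. In this \emph{normal coordinate},
\begin{align}\label{normal}
\varphi=\re\wp(z)+|z|^2+\vartheta(z),\qquad\vartheta=\bigO(|z|^4),
\end{align}
with $\wp$ a cubic polynomial. Put $\zeta=\sqrt k\,z$. On $D_L$, the distance $d$ and the measure $\sigma$ agree with the Euclidean distance and $dA(\zeta)$ up to factors $1+o(1)$. For $v\in L^2(w\,dA)$, set $v^x(\zeta):=k^{-1/2}e^{f(x)/2-k\wp(z)/2}v(z)$. Then
\begin{align}\label{localnorm}
|v|^2w\,dA(z)=|v^x(\zeta)|^2e^{-|\zeta|^2+F^x(\zeta)}dA(\zeta),\qquad|F^x|\le2\varepsilon\quad\text{on }D_L .
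\end{align}
Define $p_{x,\zeta},q_{x,\zeta}\in\hh$ by
\[
\ip{p_{x,\zeta}}{v}=e^{-|\zeta|^2/2}v^x(\zeta),\qquad\ip{q_{x,\zeta}}{v}=e^{-|\zeta|^2/2}(\partial-\bar\zeta)v^x(\zeta),\qquad v\in\hh,
\]
and put $p_x:=p_{x,0}$, $q_x:=q_{x,0}$. These vectors have bounded norms by Cauchy's estimates, and $|\ip{p_x}{v}|^2d\sigma(x)=|v(x)|^2w(x)dA(x)$.

\begin{lemma}\label{lem:local}
Let $\varepsilon$ be small and $D\ge3$. If $v\in L^2(w\,dA)$ is holomorphic in the ball $B(x,D)$, then
\[
|\ip{p_x}{v}-v^x(0)|+|\ip{q_x}{v}-\partial v^x(0)|\le Ce^{-cD}\|v\| .
\]
\end{lemma}
\begin{proof}
Let $\lambda=-c\,d(x,\cdot)$. By a partition of unity, $f-2\lambda$ is within $\bigO(\varepsilon+c)$ of a smooth function whose Laplacian for the metric is $\bigO(\varepsilon+c)$. For small $\varepsilon$ and $c\ge0$, Lemma \ref{lem:hormander} therefore gives
\begin{align}\label{horm}
\mathrm{dist}(v,\hh)\le2\|\bar\partial v\|\quad\text{in }L^2(we^{-2\lambda}dA),
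\end{align}
with $\bar\partial v$ measured in the metric. If $v_\perp=(1-\Pi)v$, then $e^{2\lambda}v_\perp$ is orthogonal to $\hh$ in this space. Thus $\|e^\lambda v_\perp\|\le2\|e^\lambda\bar\partial v\|+2c\|e^\lambda v_\perp\|$ in $L^2(w\,dA)$. Absorbing the last term and using Cauchy's estimates, we get
\begin{align}\label{vperp}
|v_\perp^x(0)|+|\partial v_\perp^x(0)|\le Ce^{-cD}\|\bar\partial v\|\quad\text{if $v$ is holomorphic in $B(x,D-1)$.}
\end{align}
Let $0\le\phi\le1$ be $1$-Lipschitz, equal to $0$ on $B(x,D-1)$ and to $1$ outside $B(x,D)$. Taking $v=\phi p_x$ in \eqref{vperp} gives $\|\phi p_x\|^2\le\ip{p_x}{\phi p_x}\le Ce^{-cD}$, and likewise for $q_x$. For a general $v$, apply these two bounds to $\phi v$, and \eqref{vperp} to $(1-\phi)v$.
\end{proof}

The proof shows that $p_x$ and $q_x$ have exponentially small tails. Hence their scalar products with $p_y$ and $q_y$ are $\bigO(e^{-cd(x,y)})$. Also, if $|g|\le1$ and $g$ is holomorphic in $B(x,D)$, the lemma applied to $gv$, $v\in\hh$, gives
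\begin{align}\label{Tg}
T_g^*p_x=\overline{g(x)}\,p_x+\bigO(e^{-cD}),\qquad T_g^*q_x=\overline{g(x)}\,q_x+\gamma_xp_x+\bigO(e^{-cD})
\end{align}
for some $\gamma_x=\bigO(1)$.

\medskip\textbf{The Hamiltonian.} Let $a(v)$ be the annihilation operators on the exterior algebra $\bigwedge\hh$, so that $\|a(v)\|=\|v\|$. We write $\Gamma(T)$ and $d\Gamma(T)$ for the multiplicative and additive second quantizations of $T$. They satisfy
\begin{align}\label{second}
a(v)\Gamma(T)=\Gamma(T)a(T^*v),\qquad[a(v),d\Gamma(T)]=a(T^*v).
\end{align}
Define
\[
B_x:=a(q_x)a(p_x),\qquad H:=\int B_x^*B_x\,d\sigma(x),\qquad K_{xy}:=[B_x,B_y^*].
\]
The $B_x$ commute with each other. In any M\"obius coordinate, and up to a phase, $p_x\wedge q_x$ represents the functional $v_1\wedge v_2\mapsto(k\Delta\varphi)^{-3/2}w\,(v_1v_2'-v_1'v_2)$ evaluated at $x$. This has two consequences. First, if $y$ has coordinate $\zeta\in D_L$ in the normal chart at $x$, then
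\begin{align}\label{wronskian}
a(q_{x,\zeta})a(p_{x,\zeta})=\theta B_y,\qquad|\theta|=1+\bigO(\varepsilon).
\end{align}
Second, $\ker H$ consists of the antisymmetric polynomials that vanish to order $3$ on the diagonals, that is, the multiples of $\prod_{i<j}(z_i-z_j)^3$. In particular $\ker H$ does not depend on $\varphi$ or $f$. The anticommutation relations give
\begin{align}\label{comm}
[a(q)a(p),a^*(p')a^*(q')]={}&\ip p{p'}\ip q{q'}-\ip p{q'}\ip q{p'}-\ip p{p'}a^*(q')a(q)-\ip q{q'}a^*(p')a(p)\nonumber\\
&+\ip p{q'}a^*(p')a(q)+\ip q{p'}a^*(q')a(p).
\end{align}
Therefore $\|K_{xy}\|\le Ce^{-cd(x,y)}$. Moreover,
\begin{align}\label{square}
\|H\Psi\|^2=\iint\ip{B_x\Psi}{K_{xy}B_y\Psi}\,d\sigma\,d\sigma+\iint\|B_xB_y\Psi\|^2d\sigma\,d\sigma=:\mathcal D+\mathcal W,
\end{align}
and $|\mathcal D|\le C\ip\Psi{H\Psi}$ by Schur's test.

We need a localized form of the planar gap. Let $\FF$ be the space of entire functions in $L^2(e^{-|\zeta|^2}dA)$, with orthonormal basis $e_j=\zeta^j/\sqrt{j!}$. Let $\mathsf p_\zeta,\mathsf q_\zeta\in\FF$ be the unit vectors representing $v\mapsto e^{-|\zeta|^2/2}v(\zeta)$ and $v\mapsto e^{-|\zeta|^2/2}(\partial-\bar\zeta)v(\zeta)$. For $A\ge1$ and $0<\tau\le1/A$, put
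\begin{gather*}
\mu(t):=\frac1{1+e^{\tau t-A}},\qquad Se_j:=\mu(j)^{1/2}e_j,\\
B^\sharp_\zeta:=\mu(|\zeta|^2)\,a(S^{-1}\mathsf q_\zeta)a(S^{-1}\mathsf p_\zeta),\qquad H_\sharp:=\int (B^\sharp_\zeta)^*B^\sharp_\zeta\,dA(\zeta).
\end{gather*}
Let $H_\flat$ be the same operator with $\mu\equiv1$. Both preserve the finite-dimensional sectors of given particle number and total degree.

\begin{lemma}\label{lem:model}
If $\tau\le\tau_0(A)$, then $H_\sharp^2\ge H_\sharp/60$ in every sector.
\end{lemma}
\begin{proof}
Below, sums over $i,j$ run over $i<j$ with $i+j=J$, and $a_j=a(e_j)$. Integration in polar coordinates gives $H_\flat=\sum_{J\ge1}b_J^*b_J$ and $H_\sharp=\sum_{J\ge1}\alpha_J^2\tilde b_J^*\tilde b_J$, where
\begin{gather*}
b_J=\sum_{i,j}c_{ij}a_ja_i,\qquad\tilde b_J=\sum_{i,j}c_{ij}r_{ij}a_ja_i,\\
c_{ij}^2=\frac{(j-i)^2}J\binom Ji2^{-J},\qquad r_{ij}^2=\frac{\mu(J/2)^2}{\mu(i)\mu(j)},\qquad\alpha_J^2=\frac{\E\,\mu(G_J/2)^2}{\mu(J/2)^2},
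\end{gather*}
and $G_J$ has density $t^{J-1}e^{-t}/(J-1)!$ on $(0,+\infty)$.

By Jensen's inequality, $\ln\alpha_J\ge\E\ln\mu(G_J/2)-\ln\mu(J/2)$. If $J\le\tau^{-3/2}$, this is at least $-\tau\sqrt J\ge-\tau^{1/4}$, because $\ln\mu$ is $\tau$-Lipschitz. If $J>\tau^{-3/2}$, the identity $\ln\mu(t)=A-\tau t-\ln(1+e^{A-\tau t})$ shows that it is at least $-e^A(1+\tau/2)^{-J}$. Thus $\inf_J\alpha_J\ge1-o(1)$ as $\tau\to0$.

With $y=e^{\tau J/2-A}$ we have $r_{ij}^2=1+2y(1+y)^{-2}\big(\cosh\frac{\tau(j-i)}2-1\big)$. Since $c_{ij}\le CJ^{-1/4}e^{-c(j-i)^2/J}$,
\[
\|\tilde b_J-b_J\|\le\sum_{i,j}c_{ij}(r_{ij}-1)\le Ce^A\tau^2J^{5/4}e^{-\tau J/2+C\tau^2J}.
\]
Hence $\sum_J\|\tilde b_J-b_J\|^2\le Ce^{2A}\tau^{1/2}$. By Theorem \ref{thm:gap}, every unit vector $\Psi\perp\ker H_\flat$ in a sector satisfies $\ip\Psi{H_\sharp\Psi}^{1/2}\ge50^{-1/2}-o(1)$, uniformly over the sectors. By \eqref{second}, $\ker H_\sharp=\Gamma(S)\ker H_\flat$, so the two kernels have the same dimension in each sector. The min-max principle gives the claim.
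\end{proof}

\begin{lemma}\label{lem:gap}
There is an absolute $\varepsilon_0>0$ such that $H^2\ge H/200$ on $\bigwedge\hh$ for every $\varepsilon_0$-admissible weight.
\end{lemma}
\begin{proof}
We will choose $A$ large, then $\varepsilon$ small, then $\tau\le\tau_0(A)$, and finally $k$ large. Put $\eta=A^{-1/2}+\varepsilon$, and let $\Psi\in\bigwedge\hh$ be a unit vector.

\emph{Step 1: a contraction into $\FF$.} Fix $o\in\hat\C$. Let $Mv$ be $e^{-2\varepsilon}$ times the Taylor polynomial of $v^o$ of degree $\lfloor L^2/2\rfloor$. Monomials are orthogonal on $D_L$, and those of degree at most $L^2/2$ have all but $o(1)$ of their mass there. So $M:\hh\to\FF$ is a contraction by \eqref{localnorm}. The $j$-th Taylor coefficient of $v^o$ is at most $C\sqrt{j+1}\,e^{L^2/2}L^{-j-1}\|v\|$. On $D_{L/10}$, the Taylor remainder and its derivative are therefore $\bigO(e^{-cL^2})\|v\|$. Together with \eqref{wronskian}, this gives
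\begin{align}\label{bB}
b_\zeta:=a(M^*\mathsf q_\zeta)a(M^*\mathsf p_\zeta)=\theta_\zeta B_x+\bigO(e^{-cL^2}),\qquad|\theta_\zeta|=1+\bigO(\varepsilon),\qquad\zeta\in D_{L/10},
\end{align}
where $x$ is the point with coordinate $\zeta$.

Let $\mathsf v\in\{\mathsf p_\zeta,\mathsf q_\zeta\}$ and $\mathsf v'\in\{\mathsf p_{\zeta'},\mathsf q_{\zeta'}\}$. If $\zeta,\zeta'$ stay in a compact set independent of $k$, then
\begin{align}\label{gram}
\ip{M^*\mathsf v}{M^*\mathsf v'}=\ip{\mathsf v}{\mathsf v'}+\bigO(\varepsilon).
\end{align}
Indeed, cut $\mathsf v$ off near $\partial D_L$ and regard the result as $v^o$ for some $v\in L^2(w\,dA)$. Then $\|v\|\le e^\varepsilon$, and $\|v-\Pi v\|=o(1)$ by \eqref{horm}. So $M\Pi v=e^{-2\varepsilon}\mathsf v+o(1)$, and $\|M^*\mathsf v\|\ge1-C\varepsilon$. The Cauchy--Schwarz inequality for the form $1-MM^*\ge0$ yields \eqref{gram}.

\emph{Step 2: a local inequality.} The map $I=(SM,(1-M^*S^2M)^{1/2}):\hh\to\FF\oplus\hh$ is an isometry. Let $H_\sharp$ act on the first factor of $\bigwedge(\FF\oplus\hh)=\bigwedge\FF\otimes\bigwedge\hh$. Write $\mu_\zeta=\mu(|\zeta|^2)$. By \eqref{second}, $B^\sharp_\zeta\Gamma(I)=\mu_\zeta\Gamma(I)b_\zeta$. We apply Lemma \ref{lem:model} to $\Gamma(I)\Psi$, which involves finitely many sectors, and expand the square as in \eqref{square}:
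\begin{align}\label{pullback}
\iint\mu_\zeta^2\mu_{\zeta'}^2\Big(\ip{b_\zeta\Psi}{X_{\zeta\zeta'}b_{\zeta'}\Psi}+\|b_\zeta b_{\zeta'}\Psi\|^2\Big)dA\,dA\ge\frac1{60}\int\mu_\zeta^2\|b_\zeta\Psi\|^2dA .
\end{align}
Here $X_{\zeta\zeta'}$ is the right-hand side of \eqref{comm}, with scalar products $\ip{\mathsf v}{S^{-2}\mathsf v'}$ and operators $a^*(M^*\mathsf v')a(M^*\mathsf v)$.

The operator $S^{-2}-1$ has kernel $e^{-A}\exp(e^\tau\zeta\bar\zeta')$. Differentiating this kernel, we find
\[
|\ip{\mathsf v}{(S^{-2}-1)\mathsf v'}|\le C\sqrt{\Xi(\zeta)\Xi(\zeta')}\,e^{-|\zeta-\zeta'|^2/4},\qquad\Xi(\zeta):=(1+\tau|\zeta|)^2e^{(e^\tau-1)|\zeta|^2-A}.
\]
Since $\tau A\le1$ and $\tau$ is small, $\mu_\zeta^2(1+\Xi(\zeta))\le C\nu(\zeta)$, where $\nu(\zeta):=\min(1,e^{(A-\tau|\zeta|^2)/2})$. Thus
\begin{align}\label{Xbound}
\mu_\zeta^2\mu_{\zeta'}^2\|X_{\zeta\zeta'}\|\le C\nu(\zeta)\nu(\zeta')e^{-|\zeta-\zeta'|^2/4}.
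\end{align}
On the disk $\mathcal B:=\{\tau|\zeta|^2\le A-\sqrt A\}$, both $\Xi$ and $1-\mu_\zeta$ are $\bigO(e^{-\sqrt A})$. By \eqref{gram},
\begin{align}\label{Xclose}
X_{\zeta\zeta'}=[b_\zeta,b_{\zeta'}^*]+\bigO(\eta),\qquad\zeta,\zeta'\in\mathcal B .
\end{align}
By \eqref{Xbound}, we may restrict the integrals in \eqref{pullback} to $D_{L/10}$ at a cost $\bigO(k^{-\infty})$. Inserting \eqref{bB}, we obtain
\begin{align}\label{localineq}
\iint\Big(\ip{B_x\Psi}{Y^o_{xy}B_y\Psi}+\omega^o_x\omega^o_y\|B_xB_y\Psi\|^2\Big)d\sigma\,d\sigma\ge\frac1{60}\int\omega^o_x\|B_x\Psi\|^2d\sigma-k^{-11}.
\end{align}
Here, for $x,y$ with coordinates $\zeta,\zeta'\in D_{L/10}$,
\[
\omega^o_x=\mu_\zeta^2|\theta_\zeta|^2\frac{dA}{d\sigma}(\zeta),\qquad Y^o_{xy}=\mu_\zeta^2\mu_{\zeta'}^2\bar\theta_\zeta\theta_{\zeta'}\frac{dA}{d\sigma}(\zeta)\frac{dA}{d\sigma}(\zeta')X_{\zeta\zeta'},
\]
and both vanish otherwise. If $\zeta,\zeta'\in\mathcal B$, then $\omega^o_x=1+\bigO(\eta)$ and $Y^o_{xy}=K_{xy}+\bigO(\eta)$, by \eqref{bB} and \eqref{Xclose}.

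\emph{Step 3: averaging.} Integrate \eqref{localineq} against $\frac\tau A\,d\sigma(o)$, and denote this integral by a bar. Recall that $|\zeta|=(1+o(1))d(o,x)$. For given $x,y$, the set of $o$ with $\zeta,\zeta'\in\mathcal B$ has measure $1+\bigO(\eta(1+d(x,y)))$. The integral of $\nu(\zeta)\mathbf 1_{\zeta\notin\mathcal B}$ is $\bigO(A^{-1/2})$. Hence $\overline{\omega_x}=1+\bigO(\eta)$, $\overline{\omega_x\omega_y}\le1+C\eta$, and
\[
\|\overline{Y_{xy}}-K_{xy}\|\le C\min\big(\eta(1+d(x,y)),\,e^{-cd(x,y)}\big)\le C\sqrt\eta\,e^{-cd(x,y)/4}.
\]
Schur's test now gives $\mathcal D+(1+C\eta)\mathcal W\ge(\frac1{60}-C\sqrt\eta)\ip\Psi{H\Psi}-k^{-9}$. For small $\eta$, \eqref{square} and the bound on $\mathcal D$ imply $H^2\ge H/70-k^{-9}$. In particular, $H$ has no eigenvalue in $[\frac1{200},\frac1{100}]$.

Finally, deform $f$ linearly to $0$, and then $\varphi$ linearly to $\varphi_0$. All these weights are admissible and the eigenvalues move continuously, so the number of eigenvalues below $\frac1{200}$ is constant. At the endpoint it equals $\dim\ker H$, by Theorem \ref{thm:gap}. Since $\ker H$ is also constant along the path, the claim follows.
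\end{proof}

\textbf{Screening.} From now on, constants may depend on $\mathcal K$ and on the number of points in a correlation function. Let $w$ be $\varepsilon_0$-admissible and $k\ge3n-1$. Let $\psi\in\bigwedge^n\hh$ be the normalized multiple of $\prod_{i<j}(z_i-z_j)^3$, and let $\mathcal P$ be the projection onto $\ker H$. The gas with weight $w$ is $|\psi|^2\prod_jw(z_j)dA(z_j)$. Its correlation functions with respect to $\sigma$ are
\[
\rho(\x)=\ip\psi{\mathcal N_\x\psi},\qquad\mathcal N_\x:=a_\x^*a_\x,\qquad a_\x:=a(p_{x_r})\cdots a(p_{x_1}),\qquad\x=(x_1,\dots,x_r).
\]
In particular they are bounded.

\begin{lemma}\label{lem:cluster}
Let $\Phi\in\bigwedge^n\hh$ and $\|\Phi\|\le1$. Suppose that $\|B_y\Phi\|\le C_0e^{-c_0D}$ whenever $d(y,\x)\le D/2$. Then $|\ip{\mathcal N_\x\psi}{(1-\mathcal P)\Phi}|\le Ce^{-cD}$, with constants depending also on $C_0,c_0$.
\end{lemma}
\begin{proof}
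Let $\xi_t=e^{-tH}\mathcal N_\x\psi$. Since $B_y\psi=0$, we have $\|B_y\xi_0\|=\|[B_y,\mathcal N_\x]\psi\|\le Ce^{-2c_1d(y,\x)}$. Choose $c_1$ so that also $\|K_{yy'}\|\le Ce^{-2c_1d(y,y')}$. From $[B_y,H]=\int K_{yy'}B_{y'}d\sigma(y')$ we get
\[
B_y\xi_t=e^{-tH}B_y\xi_0-\int_0^te^{-(t-t')H}\int K_{yy'}B_{y'}\xi_{t'}\,d\sigma(y')\,dt'.
\]
As $H\ge0$, Gr\"onwall's inequality gives $\sup_ye^{c_1d(y,\x)}\|B_y\xi_t\|\le Ce^{Ct}$. Therefore
\[
|\ip{\xi_0}{(1-e^{-tH})\Phi}|=\bigg|\int_0^t\int\ip{B_y\xi_{t'}}{B_y\Phi}\,d\sigma(y)\,dt'\bigg|\le Ce^{Ct-cD}.
\]
By Lemma \ref{lem:gap}, $\|e^{-tH}-\mathcal P\|\le e^{-t/200}$. Take $t$ to be a small multiple of $D$.
\end{proof}

\begin{lemma}\label{lem:compare}
(a) If $k=3n-1$, then $|\rho(\x,\y)-\rho(\x)\rho(\y)|\le Ce^{-cd(\x,\y)}$.

\smallskip\noindent In (b) and (c), assume either that $k=3n-1$, or that $w$, $V$ and $g$ are rotation-invariant. Let $\tilde\rho$ denote the correlation functions, also with respect to $\sigma$, of the $n$-particle gas with weight $we^V$.

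\smallskip\noindent(b) Suppose that the weights $we^{tV}$, $0\le t\le1$, are $\varepsilon_0$-admissible with the same $k$. Suppose that $V=2\,\re g$, where $|g|\le k^2$ and $g$ is holomorphic within distance $L/4$ of $\x$ in each of the corresponding metrics. Then $\tilde\rho(\x)-\rho(\x)=\bigO(k^{-\infty})$.

\smallskip\noindent(c) Suppose that $w$ is $\frac{\varepsilon_0}2$-admissible. Suppose that, for $q=1$ or $q=3$, the function $V+q\varphi_0$ is $\bigO(1)$ and has oscillation at most $\frac{\varepsilon_0}3$ on balls of radius $2L$. If $\x$ lies in a fixed compact subset of $\C$ and $V=0$ within distance $L/4$ of $\x$, then $\tilde\rho(\x)-\rho(\x)=\bigO(k^{-\infty})$.
\end{lemma}
\begin{proof}
If $k=3n-1$, the $n$-particle kernel of $H$ is $\C\psi$. If $w$ is rotation-invariant, then $\mathcal P$ preserves the total degree, and $\C\psi$ is the part of the kernel that has the degree of $\psi$. In either case, each vector $\Phi$ used below satisfies $\mathcal P\Phi=\ip\psi\Phi\psi$.

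(a) Apply Lemma \ref{lem:cluster} to $\Phi=\mathcal N_\y\psi$, and note that $\mathcal N_\x\mathcal N_\y=\mathcal N_{(\x,\y)}+\bigO(e^{-cd(\x,\y)})$.

(b) Differentiate the correlation function of $we^{tV}$ with respect to $t$. Up to a bounded factor due to the reference measure, and with all objects taken at time $t$, the result is
\[
2\,\re\Big(\rho(\x)\sum_ig(x_i)+\ip{a_\x\psi}{d\Gamma(T_g)a_\x\psi}-\rho(\x)\ip\psi{d\Gamma(T_g)\psi}\Big).
\]
By \eqref{second} and \eqref{Tg}, this equals $2\,\re\ip{\mathcal N_\x\psi}{(1-\mathcal P)\Phi}+\bigO(k^2e^{-cL})$, where $\Phi=d\Gamma(T_g)\psi$ has norm at most $k^3$. If $d(y,\x)\le L/8$, the same formulas and $a(p_y)^2=0$ give
\[
B_y\Phi=\big(a(T_g^*q_y)a(p_y)+a(q_y)a(T_g^*p_y)\big)\psi=2g(y)B_y\psi+\bigO(k^2e^{-cL})=\bigO(k^2e^{-cL}).
\]
By Lemma \ref{lem:cluster}, the derivative is $\bigO(k^3e^{-cL})=\bigO(k^{-\infty})$.

(c) Let $\hat\varphi=\min(\varphi_0,\ln(k/L^4))$. This function is $\bigO(L^{-2})$-Lipschitz for $d$, so it has oscillation $o(1)$ on balls of radius $2L$. Write $we^V=\hat w\,b$, where $b=e^{-q(\varphi_0-\hat\varphi)}\in[0,1]$. Part (b) compares $w$ with $\hat w=we^{V+q\varphi_0-q\hat\varphi}$. It remains to compare $\hat w$ with $\hat wb$, so let all objects now refer to $\hat w$.

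We have $b=1$ outside a ball of radius $CL^2$ around $\infty$, and this ball is at distance at least $c\sqrt k$ from $\x$. Let $\Phi=\Gamma(T_b)\psi$. By \eqref{second} and \eqref{Tg}, $B_y\Phi=\bigO(e^{-c\sqrt k})$ whenever $d(y,\x)\le c\sqrt k/2$, and
\[
\ip{a_\x\psi}{\Gamma(T_b)a_\x\psi}=\ip{\mathcal N_\x\psi}\Phi+\bigO(e^{-c\sqrt k})=\rho(\x)\ip\psi\Phi+\bigO(e^{-c\sqrt k}),
\]
where the last step is Lemma \ref{lem:cluster}. The left-hand side equals $\tilde\rho(\x)\ip\psi\Phi$. Jensen's inequality gives $\ip\psi\Phi=\E\prod_jb(z_j)\ge\exp\int\rho\ln b\,d\sigma\ge e^{-CL^4}$. Dividing by $\ip\psi\Phi$ proves the claim.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:limit}]
Take $\varepsilon_1=\varepsilon_0/8$. In the variable $z=\zeta/\sqrt k$, we have $w_{n,F}=e^{-k\varphi_0+f}$ with $|f|\le\varepsilon_1+o(1)$. Let $\zz=(\zeta_1,\dots,\zeta_r)\in D_{L/2}^r$.

Consider first the gas of $n+1$ particles with weight $w_{n+1,F}$. Comparing it with the round weight by Lemma \ref{lem:compare}(b), we see that its density at $\infty$ is $\frac13+o(1)$. By Lemma \ref{lem:compare}(a), conditioning on a particle at $\infty$ changes its correlation function at $\zz$ by $\bigO(k^{-\infty})$. Under this conditioning, the other particles form the $n$-particle gas with the same weight $w_{n+1,F}$.

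Next let $V=\ln(w_{n+1,F}/w_{n,F})$. Then $V=0$ on $D_L$. Moreover, $V+3\varphi_0$ differs by at most $\varepsilon_1+o(1)$ from
\[
(k+3)\ln\frac{1+|z|^2}{1+\frac k{k+3}|z|^2},
\]
which is bounded in $C^1(\hat\C)$. So Lemma \ref{lem:compare}(c) applies with $q=3$. We conclude that $\rho_{n+1,F}(\zz)-\rho_{n,F}(\zz)=\bigO(k^{-\infty})$. Summing over $n$ proves that the limit exists and that
\begin{align}\label{rate}
\rho_{n,F}(\zz)=\rho_F(\zz)+\bigO(k^{-\infty}),\qquad\zz\in D_{L/2}^r,
\end{align}
uniformly in $F$. Any $r$ points split into two groups at distance at least $1/r$ times their diameter. A truncated correlation function vanishes if all correlation functions factorize across such a splitting. The exponential bound therefore follows from Lemma \ref{lem:compare}(a), for $\rho^T_{n,F}$ on $D_L^r$ as well as in the limit.
\end{proof}

Put $R_F(\zz):=e^{-\sum_iF(\zeta_i)}\rho_F^T(\zz)$.

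\begin{lemma}\label{lem:universal}
Let $\sup|F|\le\varepsilon_1$.

\smallskip\noindent(a) Let $k=3n-1$ and $w=e^{-k\varphi+f}$ with $|f|\le\varepsilon_1$. Suppose that $F=f-k\vartheta$ on $D_L$ in the normal chart at some point. Then the correlation functions of the gas, with respect to $dA(\zeta)$, equal $\rho_F+\bigO(k^{-\infty})$ on $D_{L/2}^r$, uniformly.

\smallskip\noindent(b) $R_F$ is smooth, and each of its derivatives is $\bigO(e^{-c\max|\zeta_i-\zeta_j|})$, uniformly in $F$.

\smallskip\noindent(c) If $|F_t|\le\varepsilon_1$ and $t\mapsto e^{F_t}$ is $C^1$ for the supremum norm, then
\[
\partial_tR_{F_t}(\zz)=\int R_{F_t}(\zz,\xi)\,\partial_te^{F_t(\xi)}dA(\xi).
\]
\end{lemma}
\begin{proof}
(a) Enlarge $\mathcal K$ to contain the potentials written in their normal coordinates. In such a coordinate, the weights $w^{1-t}w_{n,F}^t$ are admissible. By \eqref{normal}, $V=\ln(w_{n,F}/w)$ equals $k\,\re\wp$ on $D_L$, and $V=\bigO(k)$ everywhere. Apply Lemma \ref{lem:compare}(b) with $g=k\wp/2$ on $D_L$ and $g=V/2$ elsewhere, and then use \eqref{rate}.

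(b) On $D_L^r$, the function $e^{-\sum F(\zeta_i)}\rho_{n,F}(\zz)$ is bounded. It equals $e^{-\sum|\zeta_i|^2}$ times the squared norm of a holomorphic vector-valued function. Recenter the Gaussian at a given point by a holomorphic factor. Cauchy's estimates then bound all derivatives there, uniformly in $n$ and $F$. These bounds pass to the limit. Interpolating on unit balls with the bound of Lemma \ref{lem:limit} gives the decay.

(c) For finite $n$, the functions $e^{-\sum F(\zeta_i)}\rho^T_{n,F}$ are the functional derivatives of the logarithm of the partition function with respect to $e^F$ on $D_L$. So the formula holds, with the integral taken over $D_L$. Integrate it in $t$ and let $n\to+\infty$, using the exponential bound and dominated convergence.
\end{proof}

If $|F|,|F^0|\le\varepsilon_1$, we can apply Lemma \ref{lem:universal}(c) repeatedly along the segment from $e^{F^0}$ to $e^F$. With $W=e^F-e^{F^0}$, this gives
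\begin{align}\label{taylor}
R_F(\zz)=\sum_{i=0}^{p-1}\frac1{i!}\int_{\C^i}R_{F^0}(\zz,\xi_1,\dots,\xi_i)\prod_{l=1}^iW(\xi_l)dA(\xi_l)+\bigO\big(\|W\|_{L^1}^p\big).
\end{align}

\begin{proof}[End of the proof of Theorem \ref{thm:sphere}]
Let $\varphi=Q$, $h=k^{-1/2}$, $f_u=\sum_ju_j\mathbf 1_{\Omega_j}$ and $X=\sum_if_u(z_i)$. Write $\mathrm{Var}_t$ and $\rho_t$ for the variance and the correlation functions of the gas with weight $e^{-kQ+tf_u}$. By Taylor's formula in $t$,
\begin{align}\label{split}
\ln\E e^X=\E X+\int_0^1(1-t)\mathrm{Var}_t(X)\,dt .
\end{align}

\emph{The mean.} By Lemma \ref{lem:universal}(a), $\rho_0(x)=R_F(0)+\bigO(k^{-\infty})$, where $F=-k\vartheta(h\zeta)\mathbf 1_{D_L}$ in the normal chart at $x$. Formula \eqref{taylor} with $F^0=0$ expands this in powers of $h$, with coefficients smooth in $x$. The first correction is $-h^2\int\vartheta_4(\xi)R_0(0,\xi)dA(\xi)$, where $\vartheta_4$ is the quartic part of $\vartheta$. By rotation invariance, only the coefficient of $|z|^4$ in $\vartheta_4$ contributes. This coefficient is $-\mathsf K(x)/8$, where $\mathsf K$ is the Gauss curvature of $\Delta Q|dz|^2$. For $Q=\varphi_0$ we have $\mathsf K=4$ and $\rho_0=n/k=\frac13+\frac{h^2}3$. This determines the two universal constants:
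\begin{align}\label{density}
\rho_0(x)=\frac13+\frac{\mathsf K(x)}{12}h^2+\bigO(h^3).
\end{align}
The measure $\sigma$ is $k/\pi$ times the area of $\Delta Q|dz|^2$. Also
\[
|\Omega_j|=|\Omega|+h\s_j|\partial\Omega|+\frac{h^2\s_j^2}2\int_{\partial\Omega}\varkappa\,d\ell+\bigO(h^3),\qquad\int_\Omega\mathsf K=2\pi\chi(\Omega)-\int_{\partial\Omega}\varkappa\,d\ell .
\]
Integrating the expansion of $\rho_0$ over $\Omega_j$ gives a complete expansion of $\E X$. Its first three terms are the parts of $C_1,C_2,C_3$ that are linear in $\vec u$.

\emph{The variance.} The total number of particles is fixed, so $\int\rho_t^T(x,y)d\sigma(y)=-\rho_t(x)$. Hence
\[
\mathrm{Var}_t(X)=-\frac12\iint\big(f_u(x)-f_u(y)\big)^2\rho_t^T(x,y)\,d\sigma(x)\,d\sigma(y).
\]
By Lemma \ref{lem:compare}(a), pairs with $d(x,y)>L/10$ contribute $\bigO(k^{-\infty})$. For the other pairs, the integrand vanishes unless $\delta(x)=hs$ with $|s|<L/8$. We parametrize $x$ by $s$ and by its nearest point $o\in\partial\Omega$.

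Use the normal coordinate at $o$, rotated so that the outer normal is the positive real direction. The metric is $(1+\bigO(|z|^2))|dz|^2$. On $D_L$ we therefore have the following, with $\varkappa=\varkappa(o)$.
\begin{itemize}
\item The point $x$ has coordinate $\zeta_s=s+\bigO(h^2)$.
\item $\frac{dA}{d\sigma}(\zeta_s)\,d\sigma(x)=\frac1{\pi h}\mathcal J(s)\,ds\,d\ell(o)$, where $\mathcal J(s)=1+h\varkappa s+\bigO(h^2)$.
\item $\partial\Omega_j$ is a graph $\re\zeta=\s_j-\frac h2\varkappa(\im\zeta)^2+\bigO(h^2)$.
\item $k\vartheta(h\zeta)=\bigO(h^2)$.
\end{itemize}
Each $\bigO(h^2)$ here stands for a complete Taylor series in $h$. Its coefficients are polynomials in $s$, or in $\re\zeta$ and $\im\zeta$, and are smooth in $o$. Truncating before the term $h^p$ leaves a remainder $\bigO(h^pL^{p+2})$.

Let $F^0=t\,\mathsf f(\re\zeta)$. Let $F=tf_u-k\vartheta$ on $D_L$ and $F=F^0$ elsewhere. Since $\vec u\in U$, we have $|F|\le\varepsilon_1$. Lemma \ref{lem:universal}(a) gives $\mathrm{Var}_t(X)=\frac1{\pi h}\int_{\partial\Omega}\mathcal I(o)\,d\ell(o)+\bigO(k^{-\infty})$, where
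\[
\mathcal I(o)=-\frac12\int_{|s|<L/8}\mathcal J(s)\,e^{t\mathsf f(s)-k\vartheta(h\zeta_s)}\int_{D_{L/2}}\big(\mathsf f(s)-f_u(\zeta)\big)^2e^{F(\zeta)}R_F(\zeta_s,\zeta)\,dA(\zeta)\,ds .
\]
We insert \eqref{taylor}, noting that $\|W\|_{L^1}=\bigO(hL^3)$. Every function of $f_u$ is a linear combination of $1$ and the indicators $\mathbf 1_{\Omega_j}$, and $R_{F^0}$ is smooth. We may thus expand the smooth factors in $h$, and expand each integral over $\Omega_j$ by applying
\[
\int^{\s_j+\epsilon}G=\int^{\s_j}G+\epsilon G(\s_j)+\frac{\epsilon^2}2G'(\s_j)+\cdots
\]
in the real direction. The coefficients so obtained are integrals of polynomials times derivatives of $R_{F^0}$, over products of intervals, vertical half-planes and strips, and vertical lines. Because of the factor $(\mathsf f(s)-f_u(\zeta))^2$, each integrand vanishes unless the segment from $s$ to $\re\zeta$ meets $[\s_1,\s_m]$. By Lemma \ref{lem:universal}(b), these integrals converge absolutely without the cutoffs at scale $L$, and removing the cutoffs costs $\bigO(k^{-\infty})$. The powers of $L$ in the remainder are absorbed by expanding one order further. We obtain
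\begin{align}\label{Iexp}
\mathcal I(o)=\sum_{i=0}^{p-1}h^i\,\mathcal I_i(o,t,\vec u)+\bigO(h^p),
\end{align}
uniformly in $o,t,\vec u$. The $\mathcal I_i$ are smooth in $\vec u$, by Lemma \ref{lem:universal}(b) and (c).

The geometry enters the four expansions above at order $h$ only through $\varkappa$, and it does so linearly. Hence $\mathcal I_0$ and $\mathcal I_1/\varkappa$ are universal. Inserting \eqref{Iexp} into \eqref{split} gives \eqref{main}, with $\Lambda$ as in \eqref{Lambda} and $\Theta=\frac1\pi\int_0^1(1-t)(\mathcal I_1/\varkappa)\,dt$.

\emph{Derivatives.} Let $G$ be the error term in \eqref{main}. Since $0\le\N(\Omega_j)\le n$, we have $\|G\|_{C^{2q}(U)}=\bigO(k^{2q})$ for $q\ge1$. The interpolation inequality $\|G\|_{C^q}^2\le C\|G\|_{C^0}\|G\|_{C^{2q}}$ shows that taking $q$ derivatives loses at most half of the decay and a factor $k^q$. As $p$ is arbitrary, the expansion may be differentiated term by term.

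\emph{Parity.} Let $m=1$ and $\s_1=0$. Replacing $\Omega$ by the interior $\Omega'$ of its complement replaces $z$ by $-z$ and $\delta$ by $-\delta$. In the four expansions above, this amounts to replacing $h$ by $-h$. So $\mathcal I_i^{\Omega'}=(-1)^i\mathcal I_i^\Omega$. On the other hand $\N(\Omega)+\N(\Omega')=n$, so the last term of \eqref{split} is the same for $(\Omega,u)$ and $(\Omega',-u)$. Comparing coefficients gives the stated parity.

\emph{Positivity.} Take $Q=\varphi_0$ and write $f=f_u$. Then
\[
\mathrm{Var}(X)=\|(1-\mathcal P)d\Gamma(T_f)\psi\|^2+\ip\psi{d\Gamma(T_{f^2}-T_f^2)\psi}.
\]
By $SU(2)$-invariance, the one-particle density matrix of $\psi$ is $\frac n{k-1}$ times the identity. Therefore
\[
\mathrm{Var}(X)\ge\frac n{2(k-1)}\iint\big(f(x)-f(y)\big)^2|\ip{p_x}{p_y}|^2d\sigma(x)\,d\sigma(y).
\]
On the round sphere, $|\ip{p_x}{p_y}|^2=e^{-d(x,y)^2}+o(1)$ when $d(x,y)$ is bounded. Dividing by $|\partial\Omega|\sqrt k$ and using Fatou's lemma gives \eqref{positive}.
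\end{proof}

\section{Proof of Theorem \ref{thm:plane}}

Choose $r_1<r_2<r_*$ with $\overline\Omega\subset D_{r_1}$, where now $D_r=\{|z|<r\}$. Choose $r_3>r_*$ with $\int_{D_{r_3}}\Delta Q\,dA<2$. By prescribing their Laplacians, we find rotation-invariant functions $\varphi$ and $\varphi^+$ such that $\varphi$ and $\varphi^+/2$ are spherical, $\varphi=Q$ on $D_{r_2}$, and $\varphi^+=Q$ on $D_{r_3}$. Let $\mathcal K$ contain $\varphi$ and $\varphi^+/2$.

\begin{lemma}\label{lem:plane}
Let $f$ be rotation-invariant and supported in $D_{r_1}$, with $|f|\le\varepsilon_1$. The $r$-point correlation functions of the $n$-particle gases with weights $e^{-kQ+f}$ and $e^{-k\varphi+f}$ differ by $\bigO(k^{-\infty})$ in $L^1(D_{r_1}^r)$, uniformly in $f$.
\end{lemma}
\begin{proof}
For $j=0,\dots,k$, let $w_j=\exp(-(k-j)\varphi-j\varphi^++f)$. This weight is $\frac{\varepsilon_0}2$-admissible with parameter $k+j$, since $((k-j)\varphi+j\varphi^+)/(k+j)$ is a convex combination of $\varphi$ and $\varphi^+/2$. We have $w_{j+1}=w_je^V$, where $V=\varphi-\varphi^+$ vanishes on $D_{r_2}$ and $V+\varphi_0$ is smooth on $\hat\C$. Applying Lemma \ref{lem:compare}(c) $k$ times with $q=1$, we see that the correlation functions of $w_0$ and $w_k$ differ by $\bigO(k^{-\infty})$ on $D_{r_1}^r$.

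The weights $w_k=e^{-k\varphi^++f}$ and $e^{-kQ+f}$ agree on $D_{r_3}$. It therefore suffices to show that, in both gases, all particles lie in $D_{r_3}$ with probability $1-\bigO(e^{-ck})$. Let $\widetilde Q$ be $Q$ or $\varphi^+$. Given the other particles, $z_1$ has density $|v|^2e^{-k\widetilde Q+f}$ for a polynomial $v$ of degree less than $k$. Monomials are orthogonal on every circle, so
\[
\mathbb P(|z_1|>r_3)\le e^{\varepsilon_1}\max_{j\le k}\frac{\int_{|z|>r_3}|z|^{2j}e^{-k\widetilde Q}dA}{\int_\C|z|^{2j}e^{-k\widetilde Q}dA}.
\]
The maximum is attained at $j=k$. It is $\bigO(e^{-ck})$, because $\widetilde Q-\ln|z|^2$ attains its minimum exactly on $|z|=r_*$ and grows at least logarithmically.
\end{proof}

\begin{proof}[End of the proof of Theorem \ref{thm:plane}]
The potentials $Q$ and $\varphi$ define the same metric near $\overline\Omega$. They therefore define the same domains $\Omega_j$ and the same geometric quantities. By Lemma \ref{lem:plane} with $f=0$, all joint moments of the $\N(\Omega_j)$ for $Q$ and for $\varphi$ agree up to $\bigO(k^{-\infty})$. So do all joint cumulants. Theorem \ref{thm:sphere} for $\varphi$ gives the second assertion.

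If $\Omega$ is rotation-invariant, then so is $f_u$. We have $\ln\E e^X=\int_0^1\E_t[X]\,dt$, where $\E_t$ refers to the weight multiplied by $e^{tf_u}$. By Lemma \ref{lem:plane} with $f=tf_u$, the values of $\ln\E e^X$ for $Q$ and for $\varphi$ differ by $\bigO(k^{-\infty})$, uniformly on $U$. The interpolation inequality of Section \ref{sec:sphere} extends this to all $\vec u$-derivatives. The first assertion now follows from Theorem \ref{thm:sphere}.
\end{proof}

\appendix
\section{The Laughlin gap and H\"ormander's estimate}\label{app}

\begin{theorem}\label{thm:gap}(From \cite[Theorem 1.1 and its planar consequence]{OAI}.)

\noindent(i) Let $U_N$ be the spin-$N/2$ representation of $SU(2)$. Let $H_N=\sum_{i<j}P_{ij}$ act on $\bigoplus_n\bigwedge^nU_N$, where $P_{ij}$ is the orthogonal projection onto spin $N-1$ of the pair $(i,j)$. For all sufficiently large $N$, $H_N^2\ge H_N/25$.

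\noindent(ii) Let $H_\infty=\sum_{i<j}P_{ij}$ act on $\bigwedge\FF$, where $P_{ij}$ is the orthogonal projection onto relative degree one of the pair $(i,j)$. Then $H_\infty^2\ge H_\infty/25$ in every sector of fixed particle number and total degree.
\end{theorem}

The proof in \cite{OAI} uses a certificate in exact rational arithmetic, and both statements are accompanied by a Lean formalization.

In our normalization, $H_\flat=\frac12H_\infty$. Indeed, the pair state annihilated by $b_J$ has relative degree one, and $\sum_{i<j}c_{ij}^2=\frac12$. For $w=e^{-k\varphi_0}$ we have $\hh=U_{k-2}$, and the vectors $p_x\wedge q_x$ span the spin-$(k-3)$ subspace, of dimension $2k-5$. Schur's lemma and a computation of the trace give
\[
H=\frac{(k-1)^2(k-2)}{k^2(2k-5)}\,H_{k-2},
\]
and the prefactor tends to $\frac12$.

\begin{lemma}\label{lem:hormander}(From \cite{Hormander}.)
Let $\Phi\in C^\infty(\C)$ with $\Delta\Phi>0$, and let $v\in L^2(e^{-\Phi}dA)$ be locally $H^1$. There is an entire function $v_0$ such that
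\[
\int|v-v_0|^2e^{-\Phi}dA\le\int\frac{|\bar\partial v|^2}{\Delta\Phi}e^{-\Phi}dA .
\]
\end{lemma}

\begin{thebibliography}{99}
\small\setlength{\itemsep}{0pt}
\bibitem{BMNS} S. Bachmann, S. Michalakis, B. Nachtergaele and R. Sims, Automorphic equivalence within gapped phases of quantum lattice systems, \emph{Comm. Math. Phys.} \textbf{309} (2012).
\bibitem{BBNY} R. Bauerschmidt, P. Bourgade, M. Nikula and H.-T. Yau, The two-dimensional Coulomb plasma: quasi-free approximation and central limit theorem, \emph{Adv. Theor. Math. Phys.} \textbf{23} (2019).
\bibitem{BESW1} C. Berthiere, B. Estienne, J.-M. St\'ephan and W. Witczak-Krempa, Full-counting statistics of corner charge fluctuations, arXiv:2211.05159.
\bibitem{BESW2} C. Berthiere, B. Estienne, J.-M. St\'ephan and W. Witczak-Krempa, Geometric expansion of fluctuations and average shadows, arXiv:2408.08364.
\bibitem{BL} J. Boursier and T. Lebl\'e, Existence of a fluid phase for the two-dimensional one-component plasma, arXiv:2611.17174.
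\bibitem{CLW} T. Can, M. Laskin and P. Wiegmann, Fractional quantum Hall effect in a curved space: gravitational anomaly and electromagnetic response, \emph{Phys. Rev. Lett.} \textbf{113} (2014).
\bibitem{CE} L. Charles and B. Estienne, Entanglement entropy and Berezin--Toeplitz operators, \emph{Comm. Math. Phys.} \textbf{376} (2020).
\bibitem{Ch} C. Charlier, Asymptotics of determinants with a rotation-invariant weight and discontinuities along circles, \emph{Adv. Math.} \textbf{408} (2022).
\bibitem{CL} C. Charlier and J. Lenells, Exponential moments for disk counting statistics of random normal matrices in the critical regime, arXiv:2205.00721.
\bibitem{Delin} H. Delin, Pointwise estimates for the weighted Bergman projection kernel in $\C^n$, using a weighted $L^2$ estimate for the $\bar\partial$ equation, \emph{Ann. Inst. Fourier} \textbf{48} (1998).
\bibitem{FL} M. Fenzl and G. Lambert, Precise deviations for disk counting statistics of invariant determinantal processes, \emph{Int. Math. Res. Not.} (2022).
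\bibitem{Gao} Q. Gao, Improving the lower bound on the Laughlin gap: an SDP search, arXiv:2610.12700.
\bibitem{Haldane} F. D. M. Haldane, Fractional quantization of the Hall effect: a hierarchy of incompressible quantum fluid states, \emph{Phys. Rev. Lett.} \textbf{51} (1983).
\bibitem{HK} M. B. Hastings and T. Koma, Spectral gap and exponential decay of correlations, \emph{Comm. Math. Phys.} \textbf{265} (2006).
\bibitem{HS} B. Helffer and J. Sj\"ostrand, On the correlation for Kac-like models in the convex case, \emph{J. Stat. Phys.} \textbf{74} (1994).
\bibitem{Hormander} L. H\"ormander, $L^2$ estimates and existence theorems for the $\bar\partial$ operator, \emph{Acta Math.} \textbf{113} (1965).
\bibitem{JLM} B. Jancovici, J. L. Lebowitz and G. Manificat, Large charge fluctuations in classical Coulomb systems, \emph{J. Stat. Phys.} \textbf{72} (1993).
\bibitem{Knabe} S. Knabe, Energy gaps and elementary excitations for certain VBS-quantum antiferromagnets, \emph{J. Stat. Phys.} \textbf{52} (1988).
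\bibitem{Lacroix} B. Lacroix-A-Chez-Toine et al., Intermediate deviation regime for the full eigenvalue statistics in the complex Ginibre ensemble, \emph{Phys. Rev. E} \textbf{100} (2019).
\bibitem{Laughlin} R. B. Laughlin, Anomalous quantum Hall effect: an incompressible quantum fluid with fractionally charged excitations, \emph{Phys. Rev. Lett.} \textbf{50} (1983).
\bibitem{Leble} T. Lebl\'e, The two-dimensional one-component plasma is hyperuniform, arXiv:2104.05109.
\bibitem{LS} T. Lebl\'e and S. Serfaty, Fluctuations of two dimensional Coulomb gases, \emph{Geom. Funct. Anal.} \textbf{28} (2018).
\bibitem{LZ} Y. Liu and Z. Zhu, Bounding the Laughlin gap from quantum geometry and two-particle energies, arXiv:2611.17871.
\bibitem{MY} Ph. A. Martin and T. Yalcin, The charge fluctuations in classical Coulomb systems, \emph{J. Stat. Phys.} \textbf{22} (1980).
\bibitem{MMO} J. Marzo, L. D. Molag and J. Ortega-Cerd\`a, Universality for fluctuations of counting statistics of random normal matrices, arXiv:2508.04386.
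\bibitem{NS} B. Nachtergaele and R. Sims, Lieb--Robinson bounds and the exponential clustering theorem, \emph{Comm. Math. Phys.} \textbf{265} (2006).
\bibitem{OAI} OpenAI, A Fock-space inequality and the Laughlin spectral gap, preprint (24 September 2026), github.com/openai/math.
\bibitem{OAI2} OpenAI, Uniform stability of the spherical Laughlin gap, preprint (5 October 2026), github.com/openai/math.
\bibitem{SK} M. G. Scheer and E. Khalaf, A hierarchy of exact lower bounds on the Laughlin spectral gap, arXiv:2610.18854.
\bibitem{SW} S. Schraven and S. Warzel, Fractional quantum Hall states: infinite matrix product representation and its implications, arXiv:2601.12165.
\bibitem{ZW} A. Zabrodin and P. Wiegmann, Large-$N$ expansion for the 2D Dyson gas, \emph{J. Phys. A} \textbf{39} (2006).
\end{thebibliography}

\end{document}
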